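\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\interior}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{A real-valued invariant of exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Taubes proved that there are uncountably many exotic $\R^4$'s, by an argument that does not attach an invariant to any of them. We define an invariant $r\in[0,\infty]$ of smoothings of $\R^4$ which takes end sums to minima and which, once it is finite, decreases strictly along every radial family. It separates the members of Taubes' family, and it is a homomorphism with uncountable image on the end-sum monoid. The main step is to show that every smoothing of $S^3\times\R$ has a smooth homology sphere cross-section, with simply connected sides, after finitely many blow-ups.
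\end{abstract}
\maketitle

\section{Introduction}

Exotic smoothings of $\R^4$ are much easier to produce than to tell apart. The first examples came from the work of Casson, Freedman and Donaldson \cite{Ca,Fr,Do}. Each has the same end as a smoothing of a punctured definite $4$-manifold whose intersection form is not diagonalizable. Taubes \cite{Tau} showed that sufficiently large concentric open balls in such an example are pairwise non-diffeomorphic, which gives uncountably many smoothings. The proof is by contradiction: a diffeomorphism between two of the balls would produce a definite manifold with a periodic end, and this is excluded by gauge theory on that end.

Several invariants of exotic $\R^4$'s have been found since then. Taylor's invariant \cite{Tay}, and the invariant that Levine and Ruberman \cite{LR} derive from twisted correction terms, take only countably many values. Gadgil's end Floer homology \cite{Ga} has been used by Eli, Hom and Lidman \cite{EHL} to distinguish a countably infinite family. This leaves the problem of finding an intrinsic invariant that separates the members of Taubes' family. One can of course fix a single such family and record which of its members embed in a given smoothing. The result depends on the family chosen, is known to be non-trivial only through Taubes' theorem, and obeys no evident sum formula. In this paper we solve the problem with an invariant that involves no choices and is a homomorphism.

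We need some terminology. A \emph{smoothing} of $\R^4$ is an oriented smooth manifold $R$ homeomorphic to $\R^4$. A homeomorphism $\R^4\to R$ determines a \emph{radial family}, whose member $R_t\subset R$ is the image of the open ball of radius $t$. The \emph{end sum} $\natural$ makes the set of oriented diffeomorphism types of smoothings into a commutative monoid, in which countably infinite sums are also defined \cite{Go}.

\begin{thm}\label{T:main}
There is an invariant $r(R)\in[0,\infty]$ of smoothings of $\R^4$, infinite for the standard one, with the following properties.
\begin{enumerate}
\item If every compact subset of $R'$ embeds smoothly in $R$, then $r(R)\le r(R')$. If $R$ and $R'$ have diffeomorphic ends, then $r(R)=r(R')$.
\item For any finite or countable end sum, $r(\natural_i\, R^i)=\inf_i r(R^i)$.
\item If $R'$ embeds smoothly in $R$ with compact closure, then $r(R')>0$, and $r(R)<r(R')$ unless both are infinite.
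\item Let $X$ be a smoothing of a once-punctured, closed, simply connected topological $4$-manifold whose form is negative definite and not diagonalizable. If $R$ and $X$ have diffeomorphic ends, then $r(R)<\infty$.
\end{enumerate}
\end{thm}

It follows that $t\mapsto r(R_t)$ is strictly decreasing for large $t$ whenever $r(R)$ is finite (Corollary~\ref{C:radial}), and by (4) this applies to Taubes' family. So $r$ is a homomorphism from the end-sum monoid to $([0,\infty],\min)$ whose image has the cardinality of the continuum. We know of no earlier homomorphism on this monoid with uncountable image. We also get a proof that there are uncountably many exotic $\R^4$'s which uses no analysis on periodic ends.

All of the gauge theory comes from invariants of homology $3$-spheres, chiefly the invariant $r_0$ of Nozaki, Sato and Taniguchi \cite{NST}, which is related to earlier work of Daemi \cite{Da}. These cannot be applied directly, because in the examples of (4) no smooth homology sphere surrounds a large compact set. In Section~\ref{S:sections} we show that this difficulty disappears after blowing up. Theorem~\ref{T:main} is proved in Section~\ref{S:proof}. In Theorem~\ref{T:examples} we give examples with explicit upper and lower bounds on $r$, and we use the correction term to obtain a second invariant, which is additive under end sum.

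\section{Cross-sections and blow-ups}\label{S:sections}

Manifolds are oriented, and they are smooth unless called topological. Embeddings and diffeomorphisms preserve orientation, and an embedding of a compact set means an embedding of some neighborhood of it. A homology sphere is an integral homology $3$-sphere. The zero lattice counts as negative definite. A \emph{blow-up} of a $4$-manifold is its connected sum with finitely many copies of $\CPb$.

\subsection*{Trading disks}

Let $A$ be a smoothing of $S^3\times\R$, or a blow-up of one. A \emph{cross-section} of $A$ is a closed connected smooth $3$-dimensional submanifold $M$ that separates the two ends. We write $A=A_-\cup_M A_+$ and orient $M$ as the boundary of $A_-$.

Cross-sections exist. Take a regular level of a smooth function that tends to $\pm\infty$ at the two ends. Each of its components separates $A$, since $H_1(A)=0$, and some component meets a line joining the ends an odd number of times. The vanishing of $H_1(A)$ also shows that a hypersurface dividing $A$ into two connected pieces is connected, so the modifications below always produce cross-sections.

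In this subsection and the next, we add the two ends to $A$ as points. Then $A$ is a closed, simply connected, negative definite topological manifold, and $A_\pm$ are compact. Adding the points changes no fundamental group, and all arcs and disks will be chosen to miss them.

\begin{lemma}\label{L:trade}
Let $\gamma_1,\dots,\gamma_k$ be a link in a cross-section $M$, with each $\gamma_i$ null-homotopic in $A_+$. After blowing up in $A_+$, there is a cross-section with sides $A'_\pm$ such that $A'_-$ is obtained from $A_-$ by attaching $2$-handles along the $\gamma_i$, and $\pi_1(A'_+)\cong\pi_1(A_+)$. The same holds with the sides exchanged.
\end{lemma}

\begin{proof}
Choose generically immersed disks in $A_+$ bounded by the $\gamma_i$. Blowing up at every double point, of either sign, makes them disjoint and embedded. Blow up once more at a point of each disk, and call the resulting disks $D_i$. Each $D_i$ now has an exceptional sphere that meets it transversely once and misses the other disks. Thus the meridians of the $D_i$ are null-homotopic in the complement of $\bigcup D_i$, and removing the disks does not change the fundamental group of $A_+$. Move tubular neighborhoods of the $D_i$ from $A_+$ to $A_-$.
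\end{proof}

\subsection*{Homology sphere cross-sections}

The next proposition is the main geometric step. Trading handles across a hypersurface goes back to Browder, Levine and Livesay \cite{BLL}. Freedman and Taylor \cite{FT1} and Stong \cite{St} used such trades to split compact simply connected $4$-manifolds along homology spheres. Their splitting theorems do not apply to our non-compact situation, where the blow-ups are necessary.

\begin{proposition}\label{P:section}
Every smoothing of $S^3\times\R$ has a blow-up containing a cross-section $M$ such that $M$ is a homology sphere and both sides of $M$ are simply connected.
\end{proposition}

\begin{proof}
We begin with any cross-section and modify it in four steps, keeping the notation $A$, $M$, $A_\pm$ throughout.

\emph{Step 1: both maps $\pi_1(M)\to\pi_1(A_\pm)$ can be made surjective.}
Choose disjoint properly embedded arcs in $A_+$, with endpoints in a $3$-ball of $M$, that represent generators of $\pi_1(A_+)$. Move their tubular neighborhoods to $A_-$. By general position $\pi_1(A_+)$ is unchanged. The new $M$ contains loops parallel to the arcs, so $\pi_1(M)\to\pi_1(A_+)$ is onto. Now do the same with generators of $\pi_1(A_-)$. This attaches $1$-handles to $A_+$, and the new generators of $\pi_1(A_+)$ are represented in the new $M$. Hence both maps are onto.

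\emph{Step 2: both sides can be made simply connected.}
Let $K_\pm$ be the kernels of the two surjections. By van Kampen's theorem, $\pi_1(M)/K_-K_+\cong\pi_1(A)=1$, so $K_+$ maps onto $\pi_1(A_-)$. Choose a link in $M$ representing elements of $K_+$ whose images generate $\pi_1(A_-)$. Lemma~\ref{L:trade} makes $A_-$ simply connected.

Van Kampen's theorem now shows that $\pi_1(A_+)$ is normally generated by finitely many loops in $M$, and these are null-homotopic in $A_-$. Applying Lemma~\ref{L:trade} with the sides exchanged makes $A_+$ simply connected, and $A_-$ remains so.

\emph{Step 3: we move all of $H_2(A)$ into $A_-$.}
At this stage $M$ need only be a rational homology sphere. Since $A_+$ is simply connected, the group $H_2(A_+,M)$ is free and is dual to $H_2(A_+)$ under the intersection pairing. By the relative Hurewicz theorem, it has a basis represented by generically immersed disks $D_1,\dots,D_k$ whose boundaries form a link in $M$. Put $D=\bigcup D_i$. The group $H_1(A_+\smallsetminus D)$ is the cokernel of the map $H_2(A_+)\to\Z^k$ given by intersection with the $D_i$, and so it vanishes.

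The group $\pi_1(A_+\smallsetminus D)$ is finitely generated, and it is normally generated by meridians. It is therefore generated by finitely many conjugates of meridians. One of Casson's finger moves \cite{Ca} imposes the relation that two given conjugates of meridians commute. After finitely many finger moves the group is abelian, and hence trivial.

Move a regular neighborhood of $D$ to $A_-$, and call the new sides $A'_\pm$ and the new cross-section $M'$. Then $A'_+$ is simply connected. The side $A'_-$ is homotopy equivalent to $A_-$ with $k$ two-cells attached, wedged with one circle for each double point of $D$. So $\pi_1(A'_-)$ is free. The region between $M$ and $M'$ is built on $M$ from handles of index at most two, and hence on $M'$ from handles of index at least two. As $A_-$ is simply connected, it follows that $\pi_1(M')\to\pi_1(A'_-)$ is onto.

We have $H_1(A_-)=0$ and $H_3(A,A_-)\cong H^1(A_+)=0$. So there are exact sequences
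\begin{gather*}
0\to H_2(A_-)\to H_2(A'_-)\to \Z\langle D_1,\dots,D_k\rangle\to0,\\
0\to H_2(A_-)\to H_2(A)\to H_2(A_+,M)\to0.
\end{gather*}
Inclusion maps the first sequence to the second and is an isomorphism on the outer terms. Thus $H_2(A'_-)\cong H_2(A)$, and the intersection form of $A'_-$ is unimodular.

\emph{Step 4: we remove the free group.}
Choose a link in $M'$ that represents a free basis of $\pi_1(A'_-)$. Its components are null-homotopic in $A'_+$, so Lemma~\ref{L:trade} applies and makes both sides simply connected. The attaching circles form a basis of $H_1(A'_-)$, so the new $2$-handles change neither $H_2(A'_-)$ nor its intersection form. The negative side is now a compact simply connected topological manifold with connected boundary and unimodular form. Its boundary is therefore a homology sphere.
\end{proof}

\subsection*{Definite cobordisms}

For homology spheres $Y$ and $Y'$, write $Y\preceq Y'$ if there is a compact connected negative definite $4$-manifold $W$ with $H_1(W)=0$ and $\partial W=Y'\sqcup -Y$. Write $Y\prec Y'$ if $W$ can be taken simply connected. We orient Brieskorn spheres as links of singularities, and we set
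\[
\rho(Y)=r_0(-Y)\in(0,\infty],
\]
where $r_0$ is the invariant of \cite{NST}. The following results are all that we use about it.

\begin{theorem}[Nozaki--Sato--Taniguchi {\cite[\S1]{NST}}]\label{T:NST}
Let $Y$ and $Y'$ be homology spheres.
\begin{enumerate}
\item If $Y\preceq Y'$, then $\rho(Y')\le\rho(Y)$.
\item If $Y\prec Y'$ and $\rho(Y)<\infty$, then $\rho(Y')<\rho(Y)$.
\item $\rho(Y\#Y')\ge\min\{\rho(Y),\rho(Y')\}$.
\item $\rho(S^3)=\infty$, and $\rho(\Sigma(2,3,6n-1))=1/(24(6n-1))$ for $n\ge1$.
\item If the instanton Fr{\o}yshov invariant $h(Y)$ is positive, then $\rho(Y)<\infty$.
\end{enumerate}
\end{theorem}

Fr{\o}yshov \cite{Fro} proved that $h(Y)>0$ if $Y$ bounds a compact negative definite $4$-manifold whose form is not diagonalizable.

\subsection*{Shells and envelopes}

Let $R$ be a smoothing of $\R^4$. A \emph{shell} in $R$ is the image $A$ of $S^3\times(0,1)$ under a topological embedding of $S^3\times\R$. It inherits a smooth structure from $R$. By the Schoenflies theorem \cite{Br}, its two boundary spheres bound closed topological balls $B_A\subset B'_A$.

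Apply Proposition~\ref{P:section} to $A$, with $A_-$ the side adjacent to $B_A$. We write $Y_A$ for the resulting homology sphere and put $V_A=B_A\cup A_-$. This is a compact smooth submanifold of a blow-up of $R$, and $\partial V_A=Y_A$. The notation suppresses the choice of blow-up and cross-section; what follows holds for every choice.

An \emph{envelope} of a compact set $C\subset R$ is a compact, simply connected, negative definite $4$-manifold $V$, bounded by a homology sphere, together with an embedding of $C$ in its interior. For example, $V_A$ is an envelope of $B_A$.

\begin{lemma}\label{L:compare}
If $A$ is a shell and $V$ is any envelope of $B'_A$, then $Y_A\prec\partial V$.
\end{lemma}

\begin{proof}
Blow up $V$ at the points of $A$ used to construct $Y_A$. The result contains $V_A$ in its interior. Let $W$ be the complement of $\interior V_A$, so that $\partial W=\partial V\sqcup -Y_A$. Since $Y_A$ is a homology sphere, the form of $W$ is an orthogonal summand of a negative definite form.

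The bicollared topological sphere $\partial B'_A$ divides $W$ into $A_+$ and $V\smallsetminus B'_A$. The first piece is simply connected by construction. The fundamental group of the second is a free factor of $\pi_1(V)=1$. Hence $W$ is simply connected.
\end{proof}

\section{The invariant and proof of Theorem~\ref{T:main}}\label{S:proof}

\subsection*{Definition of $r$}

Call a sequence of shells $A_1,A_2,\dots$ in $R$ \emph{exhausting} if $B'_{A_n}\subset\interior B_{A_{n+1}}$ for all $n$ and $\bigcup_n B_{A_n}=R$. Any homeomorphism $\R^4\to R$ provides such a sequence. By Lemma~\ref{L:compare},
\[
Y_{A_1}\prec Y_{A_2}\prec Y_{A_3}\prec\cdots.
\]
The numbers $\rho(Y_{A_n})$ are therefore non-increasing, and we define
\[
r(R)=\lim_{n\to\infty}\rho(Y_{A_n})\in[0,\infty].
\]

\begin{proposition}\label{P:bounds}
The number $r(R)$ does not depend on any of the choices. Moreover:
\begin{enumerate}
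\item $r(R)\le\rho(Y_A)$ for every shell $A\subset R$.
\item If every compact subset of $R$ has an envelope $V$ with $\rho(\partial V)\ge a$, then $r(R)\ge a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given any shell $A$, and any choice of $Y_A$, the ball $B'_A$ lies in $B_{A_n}$ for large $n$. Then $Y_A\prec Y_{A_n}$ by Lemma~\ref{L:compare}, so the limit is at most $\rho(Y_A)$. Thus the limit is the infimum of $\rho(Y_A)$ over all shells and all choices. This proves the first statement and (1). For (2), apply Lemma~\ref{L:compare} to an envelope of $B'_{A_n}$ to get $\rho(Y_{A_n})\ge a$.
\end{proof}

In the standard $\R^4$ every compact set has a round ball as an envelope, so $r(\R^4)=\infty$.

\subsection*{End sums}

We recall the construction in \cite{Go}. Choose a locally finite family of disjoint smooth rays in the standard $\R^4$, one for each summand $R^i$, and a smooth ray $\alpha_i$ in each $R^i$. Remove open tubular neighborhoods of all the rays, and glue along the resulting copies of $\R^3$. The result is $\natural_i\,R^i$. It is homeomorphic to $\R^4$, and it contains disjoint open subsets diffeomorphic to the $R^i$.

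\begin{lemma}\label{L:sum}
Every compact subset $C$ of $\natural_i\,R^i$ has an envelope that is a finite boundary connected sum $V_{A^1}\natural\cdots\natural V_{A^k}$, where $A^i$ is a shell in $R^i$.
\end{lemma}

\begin{proof}
The set $C$ meets only finitely many of the summands, say among the first $k$. For each $i\le k$, choose a topological ball $B_i\subset R^i$ whose interior contains the part of $C$ in that summand. Choose a compact initial segment of $\alpha_i$ beyond which the tubular neighborhood of $\alpha_i$ misses $B_i$. Take a shell $A^i$ whose inner ball contains $B_i$ and this segment in its interior.

The set $V_{A^i}\smallsetminus B_i$ is connected, so the segment can be continued outside $B_i$ to an embedded arc that ends on $\partial V_{A^i}$. Removing a neighborhood of this arc from $V_{A^i}$ does not change its diffeomorphism type, and it exposes a $3$-ball in the boundary. Inside $B_i$, this $3$-ball agrees with the copy of $\R^3$ used for the end sum. Treat the central $\R^4$ in the same way, using a large round ball. Gluing the pieces along the exposed $3$-balls gives the boundary connected sum, and it contains a neighborhood of $C$.
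\end{proof}

\subsection*{Proof of Theorem~\ref{T:main}}

\begin{proof}[Proof of \textup{(1)}]
Suppose that every compact subset of $R'$ embeds in $R$. Then each one has an envelope $V_A$ for some shell $A\subset R$, and $\rho(Y_A)\ge r(R)$. Proposition~\ref{P:bounds}(2) gives $r(R')\ge r(R)$.

A diffeomorphism between the ends of $R$ and $R'$ carries the tail of an exhausting sequence of shells in $R$ to an exhausting sequence in $R'$, and it preserves the outward direction. We may then use the same homology spheres for both, so $r(R)=r(R')$.
\end{proof}

\begin{proof}[Proof of \textup{(2)}]
Each $R^i$ embeds in the end sum, so $r(\natural_i\,R^i)\le\inf_i r(R^i)$ by (1). The envelopes of Lemma~\ref{L:sum} have boundary $Y_{A^1}\#\cdots\#Y_{A^k}$. By Theorem~\ref{T:NST}(3) and Proposition~\ref{P:bounds}(1),
\[
\rho(Y_{A^1}\#\cdots\#Y_{A^k})\ \ge\ \min_{i\le k}\rho(Y_{A^i})\ \ge\ \inf_i r(R^i).
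\]
Proposition~\ref{P:bounds}(2) gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of \textup{(3)}]
Regard $R'$ as an open subset of $R$ with compact closure. Choose shells $A_1$ and $A_2$ in $R$ with $R'\subset B_{A_1}$ and $B'_{A_1}\subset B_{A_2}$. The single manifold $V_{A_1}$ is an envelope of every compact subset of $R'$, so
\[
r(R')\ge\rho(Y_{A_1})>0.
\]
If $r(R')=\infty$, there is nothing more to prove. Otherwise $\rho(Y_{A_1})$ is finite. Since $Y_{A_1}\prec Y_{A_2}$, Theorem~\ref{T:NST}(2) gives
\[
r(R)\le\rho(Y_{A_2})<\rho(Y_{A_1})\le r(R').\qedhere
\]
\end{proof}

\begin{proof}[Proof of \textup{(4)}]
Let $Q$ be the intersection form of $X$. Choose a shell $A$ in the common end of $R$ and $X$, so far out that it surrounds a compact subset of $X$ carrying $H_2(X)$. Then $Y_A$ also bounds a compact submanifold of a blow-up of $X$. The form of this submanifold is negative definite and has $Q$ as an orthogonal summand. An orthogonal summand of a diagonal definite unimodular form is diagonalizable, so this form is not diagonalizable. Fr{\o}yshov's theorem gives $h(Y_A)>0$. By Theorem~\ref{T:NST}(5), $r(R)\le\rho(Y_A)<\infty$.
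\end{proof}

\begin{corollary}\label{C:radial}
Suppose that $r(R)<\infty$, and let $R_t$ be any radial family in $R$. Then for all sufficiently large $t$ the function $t\mapsto r(R_t)$ is finite, positive and strictly decreasing. Its limit is $r(R)$.
\end{corollary}

\begin{proof}
Any shell $A$ in $R$ is a shell in $R_t$ for large $t$, and then $r(R)\le r(R_t)\le\rho(Y_A)$. This proves finiteness and identifies the limit. For $s<t$, the set $R_s$ has compact closure in $R_t$, so the remaining claims follow from Theorem~\ref{T:main}(3).
\end{proof}

Smoothings that satisfy the hypothesis of Theorem~\ref{T:main}(4) are constructed in \cite[\S9.4]{GS}. Since a manifold has only two orientations, the corollary gives continuum many diffeomorphism types even if orientations are ignored.

The invariant has a limitation. If every compact subset of $R$ embeds in a closed simply connected negative definite manifold, then there are envelopes bounded by $S^3$, and $r(R)=\infty$. In particular, $r$ does not detect the exotic open subsets of $\R^4$ found by DeMichelis and Freedman \cite{DF}.

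\section{Explicit values and an additive invariant}

The construction of Section~\ref{S:proof} applies to any invariant of homology spheres that is monotone for $\preceq$. The correction term $d(Y)\in2\Z$ of Ozsv\'ath and Szab\'o \cite{OS} is additive under connected sum, changes sign with the orientation, and is non-negative if $Y$ bounds a negative definite manifold. Drilling an arc out of a cobordism shows that $Y\preceq Y'$ implies $d(Y)\le d(Y')$. For an exhausting sequence of shells we may therefore put
\[
\delta(R)=\lim_{n\to\infty}\tfrac12\, d(Y_{A_n})\in\{0,1,2,\dots,\infty\}.
\]
The proof of Proposition~\ref{P:bounds} shows that $2\delta(R)$ is the supremum of $d(Y_A)$ over all shells. It also shows that $2\delta(R)\le b$ if every compact subset of $R$ has an envelope $V$ with $d(\partial V)\le b$. The idea of attaching a limit of correction terms to an end is due to Levine and Ruberman \cite{LR}, who use cross-sections with arbitrary homology. We do not compare $\delta$ with their invariant.

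\begin{theorem}\label{T:examples}
For every finite or countable end sum, $\delta(\natural_i\,R^i)=\sum_i\delta(R^i)$. For each $n\ge1$ there are continuum many smoothings $R$ of $\R^4$, with pairwise distinct values of $r$, such that
\[
\delta(R)=1\qquad\text{and}\qquad
\frac1{24(6n+5)}\le r(R)\le\frac1{24(6n-1)}.
\]
\end{theorem}

\begin{proof}
Lemma~\ref{L:sum} and the additivity of $d$ give $\delta(\natural_i\,R^i)\le\sum_i\delta(R^i)$. For the reverse inequality, choose shells $A^i\subset R^i$ for $i\le k$, and regard the $R^i$ as disjoint open subsets of the end sum. Let $A$ be a shell in the end sum whose inner ball contains all the $B'_{A^i}$. A blow-up of $V_A$ contains disjoint copies of the $V_{A^i}$. Remove their interiors, and drill out arcs joining the new boundary components. This shows that
\[
Y_{A^1}\#\cdots\#Y_{A^k}\preceq Y_A,
\]
so $\sum_{i\le k}d(Y_{A^i})\le2\delta(\natural_i\,R^i)$. Taking suprema proves additivity.

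For the examples we adapt the standard construction of exotic $\R^4$'s from Casson handles \cite[\S9.4]{GS}. Let $T$ be the left-handed trefoil, with meridian $\mu$ and longitude $\lambda$. Let $V_n$ be obtained from $B^4$ by attaching $(-1)$-framed $2$-handles along $n$ untwisted parallel copies of $T$. Its form is $-I_n$, and its boundary is
\[
P_n=S^3_{-1/n}(T)=\Sigma(2,3,6n-1).
\]
We have $d(P_n)=2$ for all $n\ge1$ \cite{OS}. The last handle of $V_{n+1}$ gives a negative definite cobordism $W_n$ from $P_n$ to $P_{n+1}$. It is simply connected, since its fundamental group is the quotient of the group of $T$ by $\mu\lambda^{-n}$ and $\lambda$.

Put $V=V_{n+1}$. Turned upside down, $V$ consists of a collar of $P_{n+1}$, $2$-handles attached along a framed link $\ell_1,\dots,\ell_{n+1}$, and a $4$-handle. The cores of these $2$-handles give a basis of $H_2(V,P_{n+1})\cong H_2(V)$ with Gram matrix $-I_{n+1}$.

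Let $W$ be the blow-up of $W_n$ at $2n+2$ points, with exceptional classes $e_i$ and $e_i'$ for $1\le i\le n+1$. Since $W$ is simply connected, $\ell_i$ bounds an immersed disk $f_i$ in the class $e_i\in H_2(W)\cong H_2(W,P_{n+1})$. The intersection numbers of such disks, including the self-intersection numbers relative to the framings, are determined by the Gram matrix of their classes and the linking matrix of the framed link. Both matrices are the same for the $f_i$ in $W$ as for the cores in $V$. So these numbers all vanish. The classes $\beta_j=e_j'-e_j$ have even square and satisfy $f_i\cdot\beta_j=\delta_{ij}$.

These are the hypotheses of Casson's embedding theorem \cite{Ca}: in a simply connected $4$-manifold, immersed disks with vanishing intersection numbers and with dual classes of even square can be replaced by disjoint Casson handles attached along the same framed link. Let $U\subset W$ be the union of these Casson handles with an open collar of $P_{n+1}$. Every Casson handle embeds in the standard $2$-handle, preserving the attaching region, so $U$ is also an open subset of $V$.

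By Freedman's theorem \cite{Fr}, each Casson handle is homeomorphic to an open $2$-handle, so $U$ is homeomorphic to $V$ with an interior point removed. Choose a compact $U_0\subset U$, homeomorphic to $V$ minus an open ball, that is cut off by a bicollared topological $3$-sphere $S$. Van Kampen's theorem and the Mayer--Vietoris sequence show that the other side of $S$ in $V$ is contractible. By \cite{Fr} again, $R=V\smallsetminus U_0$ is a smoothing of $\R^4$.

The manifold $V$ is an envelope of every compact subset of $R$. Hence
\[
r(R)\ge\rho(P_{n+1})\qquad\text{and}\qquad\delta(R)\le1.
\]
Now take a shell $A\subset U\smallsetminus U_0$ parallel to $S$. It is a shell in $R$, whose outer side faces $U_0$. It also lies in $W$, where it separates $P_n$ from $U_0$. So $Y_A$ cuts a blow-up of $W$ into two pieces, and the one that contains $P_n$ shows that $P_n\preceq Y_A$. Hence
\[
r(R)\le\rho(Y_A)\le\rho(P_n)\qquad\text{and}\qquad 2\delta(R)\ge d(Y_A)\ge2.
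\]
The same four inequalities hold for each member $R_t$ of a radial family that contains $B'_A$. Theorem~\ref{T:NST}(4) converts them into the stated bounds, and Theorem~\ref{T:main}(3) shows that the numbers $r(R_t)$ are distinct.
\end{proof}

It follows that $\delta$ maps the end-sum monoid onto $\{0,1,2,\dots,\infty\}$. The universal smoothing $\U$ of Freedman and Taylor \cite{FT2} contains every smoothing of $\R^4$, so $r(\U)=0$ and $\delta(\U)=\infty$. By Corollary~\ref{C:radial}, the invariant $r$ also separates all sufficiently large members of any radial family in $\U$. We do not know whether the image of $r$ contains an interval.

\end{document}
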